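# Finite jet determination for degenerate CR manifolds: the smooth case and the nonminimal case

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth CR diffeomorphisms of a smooth, holomorphically nondegenerate CR manifold of finite type are determined by a finite jet at any point. The manifold may have any codimension and need not be embeddable. We also prove finite jet determination, with locally bounded jet order, at every point of a connected, real-analytic, holomorphically nondegenerate generic submanifold that is of finite type somewhere. The method adapts Zimmer's cone-and-Grönwall argument for boundary rigidity to the linearized CR equations.

## 1. Introduction

Smooth means $C^\infty$, and *flat* means vanishing to infinite order. A CR manifold is a manifold $M$ of dimension $m=2n+d$ with an involutive rank $n$ subbundle $\mathcal V\subset\mathbb CTM$ such that $\mathcal V\cap\bar{\mathcal V}=0$. We assume $n,d\ge1$, put $N=n+d$, and let $L_1,\dots,L_n$ be a local frame of $\mathcal V$.

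The manifold is of *finite type* at $p$ if the $L_j,\bar L_j$ and their iterated brackets span $\mathbb CT_pM$. It is *holomorphically nondegenerate* at $p$ if no nonzero formal holomorphic vector field is tangent to its formal embedding in $\mathbb C^N$ at $p$ (see §5).

The finite jet determination problem asks when CR maps are determined by finitely many derivatives at one point. See the surveys [Ro, LM3].

### Previous results

**Smooth manifolds.** For Levi-nondegenerate hypersurfaces, 2-jets suffice, by work of Cartan, Tanaka and Chern–Moser. Finite jet determination for *finitely nondegenerate* manifolds and maps, with source of finite type, is due to Ebenfelt [Eb], Ebenfelt–Lamel [EL] and Kim–Zaitsev [KZ].

Beyond this, Bertrand–Della Sala [BD] and Bertrand–Della Sala–Lamel [BDL] used stationary discs to treat perturbations of certain generically Levi-nondegenerate homogeneous model hypersurfaces. Their results also allow finite smoothness. See [AB] for recent work and open questions on this approach in higher codimension.

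Under finite type and holomorphic nondegeneracy alone, it is known that a finite jet determines the *Taylor series* of the map (Baouendi–Mir–Rothschild [BMR], Juhlin [Ju]; see also [BER3, LM2]). These results do not exclude a nontrivial automorphism that differs from the identity by a flat map.

**Real-analytic manifolds.** Here the difficulty is at points of infinite type. A conjecture going back to Baouendi, Ebenfelt, Mir and Rothschild (see [BMR, Ro, LM1]) predicts finite jet determination at every point of a connected holomorphically nondegenerate generic submanifold that is of finite type somewhere. It is known at points of finite type [BMR]. For hypersurfaces it was proved in $\mathbb C^2$ in [ELZ], in the generically Levi-nondegenerate case in [LM1], and in general in [Ju]. To my knowledge it has remained open in higher codimension.

### New results

Let $f:M\to M'$ be a smooth CR map. Primes denote objects on $M'$. Let $T'\subset\mathbb CT^*M'$ be the annihilator of $\mathcal V'$, which has rank $N'$. Let $\theta^1,\dots,\theta^{d'}$ be a real frame of $T'\cap\bar T'$. Since $\mathcal V'$ is involutive, the formula
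$$D_j(\eta\circ f)=d\eta(f_*L_j,\cdot\,)$$
and the Leibniz rule along $L_j$ define operators $D_j$ on sections of $f^*T'$.

A *Levi determinant of length at most $\ell$* is the determinant of $N'$ sections of the form $D_{j_1}\cdots D_{j_s}(\theta^a\circ f)$ with $0\le s\le\ell$. The ideal generated by these determinants does not depend on the frames.

**Definition.** The map $f$ is *$(\ell,\nu)$-nondegenerate* at $p$ if some Levi determinant of length at most $\ell$ vanishes to order at most $\nu$ at $p$. It is *nondegenerate* at $p$ if this holds for some $\ell,\nu$.

These conditions are open in $p$. The case $\nu=0$ is finite nondegeneracy. The identity map is nondegenerate at $p$ exactly when $M$ is holomorphically nondegenerate at $p$ (§5).

**Theorem A.** *Let $M,M'$ be smooth CR manifolds of any dimensions, with $M$ of CR codimension $d$ and of finite type at $p$. Let $f,g:M\to M'$ be smooth CR maps, with $f$ $(\ell,\nu)$-nondegenerate at $p$. If*
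$$j^k_pf=j^k_pg,\qquad k=(d+1)(\ell+\nu),$$
*then $f=g$ near $p$.*

**Corollary B.**

1. *If a smooth CR manifold is of finite type and holomorphically nondegenerate at $p$, then germs at $p$ of smooth CR diffeomorphisms are determined by their $k$-jets, for some $k$. One $k$ works at all points near $p$.*
2. *Let $M\subset\mathbb C^N$ be a smooth generic submanifold, essentially finite and of finite type at each point. Then germs at $p$ of smooth finite CR maps into generic submanifolds of $\mathbb C^N$ of the same dimension are determined by a jet whose order depends only on $(M,p)$.*
3. *Let $\Omega\subset\mathbb C^N$, $N\ge2$, be a smoothly bounded pseudoconvex domain of finite D'Angelo type. There is $k=k(\Omega)$ such that any $\varphi\in\operatorname{Aut}(\Omega)$ with $\varphi(z)=z+o(|z-p|^k)$ at some $p\in\partial\Omega$ is the identity.*

**Theorem C.** *Let $M\subset\mathbb C^N$ be a connected, real-analytic, holomorphically nondegenerate generic submanifold of any codimension, of finite type at some point. For every compact $E\subset M$ there is $k$ with the following property. For each $p\in E$, formal (in particular, convergent) biholomorphisms of $(\mathbb C^N,p)$ preserving $M$ are determined by their $k$-jets at $p$.*

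Section 7 shows that neither hypothesis of Theorem A can be weakened to hold only on a dense set.

### Method

Zimmer [Zi] proves boundary rigidity for automorphisms of domains carrying a suitable invariant metric of bounded curvature. He works in a cone at the boundary point, where the geometry degenerates only polynomially. He propagates the difference from the identity by Grönwall's inequality for a linearized equation, the Jacobi equation. High-order vanishing then beats the polynomial loss.

We use this scheme inside the CR manifold, in a cone that avoids the degenerate locus. No invariant metric is available there. The Jacobi equation is replaced by a finite-rank system extracted from the linearized CR equations (Lemma 2). The curvature bound is replaced by the main new ingredient, Lemma 3: at a point of finite type, this system has flat coefficients after a suitable singular change of unknowns.

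## 2. The linearized equations

Take real coordinates $x$ centered at $p$, and $y$ near $f(p)$. A map $g$ is CR if and only if
$$\sum_\mu\eta_\mu(g)\,L_jg^\mu=0$$
for all $j$ and all $\eta=\sum\eta_\mu dy^\mu$ in a frame of $T'$. Write $g=f+u$. The part of this equation that is linear in $u$ is
$$\sum_\mu\eta_\mu(f)L_ju^\mu+\sum_{\kappa,\mu}(\partial_\kappa\eta_\mu)(f)\,u^\kappa L_jf^\mu
=L_j\langle\eta\circ f,u\rangle-\langle D_j(\eta\circ f),u\rangle. \tag{1}$$

Let $\mathcal L$ be the system consisting of the operators (1) and their complex conjugates. If $g$ is CR, Taylor's formula writes each component of $\mathcal Lu$ as a sum of terms $c(x,u)u^\kappa u^\mu$ and $c(x,u)u^\kappa\partial_iu^\mu$, with $c$ smooth. Hence, near $0$,
$$|\partial^\alpha\mathcal Lu|\le C_\alpha|j^{|\alpha|+1}u|^2, \tag{2}$$
where $|j^bu|=\max_{|\beta|\le b}|\partial^\beta u|$. For formal CR maps $g$ with $g(p)=f(p)$, the same formula gives
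$$\operatorname{ord}\mathcal Lu\ge2\operatorname{ord}u-1. \tag{3}$$

We use two coefficient rings.

* **Smooth case.** $A$ is the ring of germs at $0$ of smooth complex functions, $\mathfrak f$ is the prime ideal of flat germs, and $R=A_{\mathfrak f}$. By Borel's theorem, $A/\mathfrak f=O:=\mathbb C[[x]]$. So $R$ is local, with residue field $K=\operatorname{Frac}O$.
* **Analytic case.** $A=\mathbb C\{x\}$ and $R=K=\operatorname{Frac}A$.

In both cases, nondegeneracy of $f$ means that some Levi determinant is a unit of $R$. We assume this in §§2–4.

Let $\mathcal D$ be the ring of differential operators with coefficients in $R$. Let $\mathcal N$ be the quotient of $\mathcal D^{m'}$ by the left submodule generated by the rows of $\mathcal L$, and let $e=(e^1,\dots,e^{m'})$ be the classes of the unit rows. A relation $\sum P_\mu e^\mu=0$ in $\mathcal N$ means that the operator $u\mapsto\sum P_\mu u^\mu$ has the form $P\mathcal L$.

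List the fields $L_j,\bar L_j$ as $Y_1,\dots,Y_{2n}$.

**Lemma 1.** *For each $i$ there is an increasing sequence of finitely generated, $Y_i$-stable $A$-submodules $F_{i,b}\subset\mathcal N$ with $\bigcup_bRF_{i,b}=\mathcal N$.*

*Proof.* Let $F$ be the finitely generated $A$-module of all $\langle\sigma,e\rangle$, where $\sigma$ is a section of $f^*T'$. Define $\bar F$ in the same way from $f^*\bar T'$. By (1),
$$L_j\langle\sigma,e\rangle=\langle D_j\sigma,e\rangle .$$
So $F$ is stable under the $L_j$. Likewise $\bar F$ is stable under the $\bar L_j$.

The elements $\langle\theta^a\circ f,e\rangle$ lie in $F\cap\bar F$. Applying words in the $L_j$ to them, and then using Cramer's rule and nondegeneracy, we get $F\subset\mathcal D\bar F$. Similarly $\bar F\subset\mathcal DF$. Since $T'+\bar T'=\mathbb CT^*M'$, every $e^\mu$ lies in $F+\bar F$. Therefore $\mathcal DF=\mathcal D\bar F=\mathcal N$.

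For $Y_i=L_j$, take $F_{i,b}=\sum_{|\alpha|\le b}A\,\partial^\alpha F$. It is $Y_i$-stable because $[Y_i,\partial^\alpha]$ has order at most $|\alpha|$. For $Y_i=\bar L_j$, use $\bar F$. ∎

## 3. The structure of $\mathcal N$

The next lemma is an algebraic counterpart of the Segre set arguments of [BER2, KZ].

**Lemma 2.** *Suppose the $Y_i$ and their iterated brackets span $K^m$ after reduction to $K$. Then $\mathcal N$ is a finitely generated $R$-module.*

*Proof.* Let $\lambda$ be an indeterminate. Call a set of operators on $\mathcal N[[\lambda]]$ *bounded* if, for each finitely generated $R$-submodule $F\subset\mathcal N$, there is another such submodule $F'$ such that every operator in the set maps $F[[\lambda]]$ into $F'[[\lambda]]$. A product of finitely many bounded sets is bounded.

By Lemma 1, the set $\{Y_i^a:a\ge0\}$ is bounded, and so is each operator $\exp(c\lambda Y_i)$ with $c\in\mathbb C$. Consider
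$$X=\Phi Y_i\Phi^{-1},\qquad \Phi=\exp(c_1\lambda Y_{i_1})\cdots\exp(c_s\lambda Y_{i_s}),\quad s\ge0. \tag{4}$$
The set $\{X^a:a\ge0\}=\Phi\{Y_i^a\}\Phi^{-1}$ is bounded. Moreover
$$X=\exp(c_1\lambda\operatorname{ad}Y_{i_1})\cdots\exp(c_s\lambda\operatorname{ad}Y_{i_s})\,Y_i$$
is a vector field with coefficients in $R[[\lambda]]$.

The reductions of the fields (4) span $K((\lambda))^m$. Indeed, suppose a covector $\omega\in K[[\lambda]]^m$ annihilates all of them. Each $\lambda$-coefficient of $\langle\omega,X\rangle$ is a polynomial in $c_1,\dots,c_s$ that vanishes on $\mathbb C^s$, so it is zero. The coefficient of $c_1\cdots c_s$ shows that $\omega$ annihilates $[Y_{i_1},[\dots,[Y_{i_s},Y_i]\dots]]$. By hypothesis, $\omega=0$.

Choose fields $X_1,\dots,X_m$ of the form (4) whose determinant $J\in R[[\lambda]]$ has nonzero image in $K[[\lambda]]$. Write $X^\beta=X_1^{\beta_1}\cdots X_m^{\beta_m}$. The set of all $X^\beta$ is bounded. So there is one finitely generated $F'$ with $X^\beta e^\mu\in F'[[\lambda]]$ for all $\beta,\mu$.

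By Cramer's rule, $J^{|\alpha|}\partial^\alpha$ has the same principal symbol as an $R[[\lambda]]$-combination of the $X^\beta$ with $|\beta|=|\alpha|$. Induction on the order gives, for some $q=q(\alpha)$,
$$J^q\partial^\alpha=\sum_{|\beta|\le|\alpha|}a_\beta X^\beta,\qquad a_\beta\in R[[\lambda]].$$
Thus $J^q\partial^\alpha e^\mu\in F'[[\lambda]]$. The element $\partial^\alpha e^\mu$ does not depend on $\lambda$. Some $\lambda$-coefficient of $J^q$ has nonzero image in $K$, and so is a unit of $R$. Hence $\partial^\alpha e^\mu\in F'$ for all $\alpha,\mu$, and $\mathcal N=F'$. ∎

**Lemma 3.** *In the smooth case, suppose $M$ is of finite type at $0$. Then $\mathcal N$ has $R$-module generators $s_1,\dots,s_r$ such that $\partial_js_a\in\sum_b\mathfrak fR\,s_b$ for all $j,a$.*

*Proof.* By Lemma 2, $V=\mathcal N/\mathfrak f\mathcal N$ is a finite-dimensional $K$-vector space. Derivatives of flat germs are flat, so the $\partial_j$ act on $V$. We construct a basis of $V$ killed by all $\partial_j$.

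*Step 1: one divisor.* Let $\pi$ be an irreducible element of the factorial ring $O$. Let $O_\pi$ be the localization at the prime ideal $(\pi)$, a discrete valuation ring.

Some $Y=Y_i$ satisfies $Y\pi\notin(\pi)$. Otherwise all brackets would preserve $(\pi)$. By finite type, each $\partial_j$ is an $O$-combination of brackets, so it would preserve $(\pi)$ too. This is impossible, because some $\partial_j\pi$ has lower order than $\pi$.

For large $b$, the image of $F_{i,b}$ spans $V$. Let $\Lambda_\pi$ be its $O_\pi$-span. It is a $Y$-stable *lattice*, that is, a finitely generated $O_\pi$-submodule spanning $V$. The module
$$\Lambda'=\Lambda_\pi+\sum_j\partial_j\Lambda_\pi$$
is also a lattice. It is $Y$-stable, since $Y\partial_j=\partial_jY+[Y,\partial_j]$.

Suppose $v\in\Lambda'\setminus\Lambda_\pi$. Write $v=\pi^{-q}w$ with $q\ge1$ and $w\in\Lambda_\pi\setminus\pi\Lambda_\pi$. Then
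$$Yv=-q(Y\pi)\pi^{-q-1}w+\pi^{-q}Yw$$
has a pole of order exactly $q+1$ relative to $\Lambda_\pi$. Iterating gives elements of $\Lambda'$ with unbounded pole order, which contradicts finite generation. So $\Lambda'=\Lambda_\pi$, and $\Lambda_\pi$ is stable under every $\partial_j$.

*Step 2: all divisors.* Fix a basis of $V$ and let $\Lambda^0$ be its $O$-span. Let $\gamma\in O\setminus\{0\}$ be a common denominator of the matrices of the $\partial_j$ in this basis. For the finitely many primes $\pi$ dividing $\gamma$, take $\Lambda_\pi$ from Step 1. For all other primes take $\Lambda_\pi=O_\pi\Lambda^0$, which is also stable under every $\partial_j$.

Put $\Lambda=\bigcap_\pi\Lambda_\pi$. Since $\bigcap_\pi O_\pi=O$, we have
$$\gamma^q\Lambda^0\subset\Lambda\subset\gamma^{-q}\Lambda^0$$
for some $q$. Thus $\Lambda$ is a finitely generated $O$-module that spans $V$ and is stable under every $\partial_j$.

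*Step 3: a horizontal basis.* We use the classical Taylor projector (cf. [Ka, §8]). The module $\Lambda$ is $(x)$-adically complete, so for $v\in\Lambda$ the series
$$Tv=\sum_\alpha\frac{(-x)^\alpha}{\alpha!}\,\partial^\alpha v$$
converges in $\Lambda$. It satisfies $\partial_jTv=0$ and $Tv\equiv v \bmod (x)\Lambda$. By Nakayama's lemma, the elements $Tv$ generate $\Lambda$. Hence some of them form a basis of $V$.

Lift this basis to $s_1,\dots,s_r\in\mathcal N$. By Lemma 2 and Nakayama's lemma over $R$, these elements generate $\mathcal N$. Finally, $\partial_js_a\in\mathfrak f\mathcal N=\sum_b\mathfrak fR\,s_b$. ∎

Write $s=Se$, $e=Qs$ and $\partial_js=B_js$, where $S$ is a matrix over $\mathcal D$ and $Q,B_j$ are matrices over $R$. By the definition of $\mathcal N$, there are matrices $P_0,\dots,P_m$ over $\mathcal D$ giving exact operator identities
$$\mathrm{Id}=QS+P_0\mathcal L,\qquad \partial_j\circ S=B_jS+P_j\mathcal L. \tag{5}$$
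In the situation of Lemma 3, we take the entries of $B_j$ in $\mathfrak fR$. If $\mathcal N=0$, the terms involving $S$ are absent.

## 4. Unique continuation

**Theorem 4.** *Let $M$ be connected and everywhere of finite type. Let $f,g:M\to M'$ be smooth CR maps, with $f$ everywhere nondegenerate. If $f$ and $g$ agree to infinite order at one point, then $f=g$.*

*Proof. Step 1: equality on cones.* Let $q$ be any point where $f$ and $g$ agree to infinite order. Center the coordinates at $q$, so that $u=g-f$ is flat at $0$.

There is a non-flat germ $\delta$ such that the coefficients of $S,Q,B_j,P_j$ have the form $c/\delta$ with $c$ smooth, and (5) holds near $0$ wherever $\delta\ne0$. For $B_j$ the numerators are flat. Let $\delta_*$ be the lowest nonzero homogeneous term of the Taylor series of $\delta$.

Let $\Gamma$ be any closed convex cone with vertex $0$ and nonempty interior such that $\delta_*\ne0$ on $\Gamma\setminus\{0\}$. Put
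$$\Gamma_t=\Gamma\cap\{|x|\le t\},\qquad \varepsilon(t)=\sup_{\Gamma_t}|u|.$$
We claim that $\varepsilon(t)=0$ for small $t$.

On $\Gamma$ near $0$, the function $|\delta|$ is bounded below by a positive multiple of a power of $|x|$. So all the coefficients are $O(|x|^{-a})$ for some $a\ge0$, and the $B_j$ are bounded. Choose an integer $b\ge1$ larger than the orders of all the $P_j$.

On the convex body $\Gamma_1$ we have the standard interpolation inequality [Hö, Appendix A]
$$\|v\|_{C^b}^2\le C\|v\|_{C^0}\|v\|_{C^{2b}}.$$
Apply it to $v(x)=u(tx)$. Since $u$ is flat, for small $t$ we get
$$\sup_{\Gamma_t}|j^bu|^2\le Ct^{-2b}\,\varepsilon(t)\sup_{\Gamma_t}|j^{2b}u|\le Ct^{2a+1}\varepsilon(t).$$
By (2), for small $x\in\Gamma\setminus\{0\}$,
$$|P_j\mathcal Lu(x)|\le C|x|^{a+1}\varepsilon(|x|),\qquad 0\le j\le m. \tag{6}$$

Put $w=Su$. By flatness, $w(x)\to0$ as $x\to0$ in $\Gamma$. For unit vectors $v\in\Gamma$, (5) and (6) give
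$$\Big|\frac d{dt}w(tv)\Big|\le C|w(tv)|+Ct^{a+1}\varepsilon(t),$$
with $C$ independent of $v$. Since $\varepsilon$ is nondecreasing, Grönwall's inequality yields $|w(x)|\le C|x|^{a+2}\varepsilon(|x|)$. The first identity in (5) now gives
$$|u(x)|\le C|x|^{-a}|w(x)|+C|x|^{a+1}\varepsilon(|x|)\le C|x|\,\varepsilon(|x|).$$
Thus $\varepsilon(t)\le Ct\,\varepsilon(t)$ for small $t$, which proves the claim.

*Step 2: equality everywhere.* Let $\Sigma$ be the nonempty closed set where $f$ and $g$ agree to infinite order. Suppose $\Sigma\ne M$. Since $M$ is connected, some open coordinate ball disjoint from $\Sigma$ has a boundary point $q\in\Sigma$.

Apply Step 1 at $q$. The nonzero polynomial $\delta_*$ cannot vanish on a half-space, so it is nonzero at some direction pointing strictly into the ball. Take $\Gamma$ to be a narrow cone around this direction. For small $t$, the interior of $\Gamma_t$ lies in the ball. By Step 1 it also lies in $\Sigma$, a contradiction. ∎

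## 5. Proofs of Theorem A and Corollary B

### Formal embeddings

By the formal Frobenius theorem there are $Z_1,\dots,Z_N\in O$, vanishing at $0$ and with independent differentials there, such that the series killed by all the $L_j$ are exactly the series in $Z$. Put $\zeta=\bar Z$. Then
$$O=\mathbb C[[Z,\zeta]]/(\rho_1,\dots,\rho_d),$$
where $\rho$ defines a formal generic submanifold of $\mathbb C^N$. This is the formal embedding of $M$. Define $W$ and $\rho'$ in the same way for $M'$. Then $W\circ f=F(Z)$ for a formal holomorphic map $F$.

In the frame $dW_1,\dots,dW_{N'}$, the operator $D_j$ acts componentwise as $L_j$. The $\theta^a$ span the same module as the forms $\partial\rho'_a$. So the Taylor series of the Levi determinants of length at most $\ell$ generate the same ideal as the $N'\times N'$ minors of the matrix with rows
$$L^I\big[\rho'_{a,W}(F,\bar F)\big],\qquad 1\le a\le d',\quad |I|\le\ell. \tag{7}$$
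Here $L^I$ denotes a word in the $L_j$, and the subscript $W$ denotes the gradient in $W$.

Consider $f=\mathrm{id}$. Split $\zeta=(\chi,\tau)$ so that the defining ideal is generated by $\tau-\Theta(\chi,Z)$. In the coordinates $(Z,\chi)$ we may take $L_j=\partial/\partial\chi_j$, and the rows become $-\partial_\chi^\alpha\Theta_{a,Z}$. A tangent formal holomorphic field annihilates all these rows. Conversely, if all their $N\times N$ minors vanish, the rows at $\chi=0$ have a common nonzero annihilator $c(Z)\in\mathbb C[[Z]]^N$. Then $\sum c_j(Z)\partial/\partial Z_j$ kills $\Theta$, so it is tangent. Thus the identity is nondegenerate exactly when $M$ is holomorphically nondegenerate.

### Proof of Theorem A

The hypotheses on $M$ and $f$ hold on a connected neighborhood of $p$. By Theorem 4, it suffices to show that $f$ and $g$ have the same Taylor series at $p$. This step follows the Segre set method of [BER3, BMR], keeping track of orders.

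Write $W\circ g=F(Z)+U(Z)$, so that $\operatorname{ord}U\ge k+1>\nu$. Subtracting $\rho'(F,\bar F)=0$ from $\rho'(F+U,\bar F+\bar U)=0$ gives, in $O$,
$$aU+a'\bar U=0,\qquad a=\int_0^1\rho'_W(F+sU,\bar F)\,ds,$$
for some matrix $a'$. Since $L_jU=0$, we obtain
$$(L^Ia)U=-L^I(a'\bar U).$$
Modulo the ideal generated by $U$, the rows of the $L^Ia$ are the rows (7). So one of their $N'\times N'$ minors, $\Delta$, has order at most $\nu$. By Cramer's rule, each component $U_i$ satisfies
$$\Delta U_i\in\big(\partial^\beta\bar U:\ |\beta|\le\ell\big). \tag{8}$$

Let $x(t)$ be a formal map in any number of variables, with complex coefficients and $x(0)=0$. For $h\in O$, define the *order of $h$ along $x(t)$* to be the order in $y$ of $h(x(t)+y)$. This order is independent of formal coordinates and additive on products. It drops by at most one under differentiation, and it is at most the order of $h$ at $0$.

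For a formal map $v(t)$ into $(\mathbb C^N,0)$, put
$$o(v)=\min\{|\alpha|:(\partial_Z^\alpha U)(v(t))\not\equiv0\}.$$
Suppose $\rho(v',\bar v)=0$, where the bar conjugates coefficients. Then $(Z,\zeta)=(v',\bar v)$ defines a map $x(t)$ as above. Each of $Z$ and $\zeta$ is part of a coordinate system for $O$. So the orders of $U$ and $\bar U$ along $x(t)$ are $o(v')$ and $o(v)$. By (8),
$$o(v')\ge o(v)-\ell-\nu. \tag{9}$$

We now use the finite type criterion of [BER4]. For a formal generic submanifold of codimension $d$ and of finite type, there are formal maps $v^0=0,v^1,\dots,v^{d+1}$ into $(\mathbb C^N,0)$, the iterated Segre maps, such that $\rho(v^{j+1},\bar v^j)=0$ and $v^{d+1}$ has generic rank $N$.

By (9),
$$o(v^{d+1})\ge k+1-(d+1)(\ell+\nu)=1.$$
Thus $U\circ v^{d+1}=0$, and the rank condition gives $U=0$. Since $(W,\bar W)$ contains a formal coordinate system on $M'$, the Taylor series of $f$ and $g$ coincide. ∎

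### Proof of Corollary B

(1) Given two germs $h_1,h_2$ with the same $k$-jet, apply Theorem A to $f=\mathrm{id}$ and $g=h_2^{-1}\circ h_1$. The same pair $(\ell,\nu)$ works at all nearby points.

(2) Under these hypotheses, Lamel and Mir [LM2] proved that a jet of order depending only on $(M,p)$ determines the Taylor series. By Theorem A, it remains to show that a finite map $f$ is nondegenerate.

For a finite map, the Jacobian matrix $F_Z$ is invertible over $K$. Write $\rho'(F,\bar F)=c\rho$ in $\mathbb C[[Z,\zeta]]$, with $c$ a $d\times d$ matrix. Differentiating in $Z$ gives $\rho'_W(F,\bar F)F_Z=c\rho_Z$ in $O$. Hence $c$ is invertible over $K$. Since $L_jF_Z=0$, the rows $L^I[\rho'_{a,W}(F,\bar F)]F_Z$ and the rows $L^I\rho_{a,Z}$ have the same $K$-span. This span is $K^N$, because essential finiteness implies holomorphic nondegeneracy [BER1].

(3) Automorphisms of $\Omega$ extend smoothly to $\bar\Omega$ [Ca, BL]. A hypersurface of finite D'Angelo type is of finite type and essentially finite (see [BER1, LM2]), hence holomorphically nondegenerate. By (1) and compactness, one $k$ works at all points of $\partial\Omega$. So $\varphi$ is the identity on an open piece of $\partial\Omega$, and therefore on $\Omega$. ∎

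## 6. Proof of Theorem C

At a point of infinite type Lemma 3 is unavailable. We again restrict (5) to generic lines, but use an indicial equation in place of Grönwall's inequality. Singular ODEs were used for hypersurfaces in [ELZ].

Fix a point of $M$ and real-analytic coordinates centered there. We work in the analytic case of §2, with $f=\mathrm{id}$. Since $M$ is connected, it is finitely nondegenerate and of finite type on a dense open set [BER1]. So some Levi determinant is nonzero in $A$, and the brackets span $K^m$.

By Lemma 2, $\mathcal N$ has a finite basis $s_1,\dots,s_r$ over the field $R$. We obtain identities (5), with the coefficients of $S,Q,B_j,P_j$ in $\delta^{-1}A$ for some $\delta\in A\setminus\{0\}$.

Call a positive integer $\kappa$ *admissible* at a point $p\in\mathbb C^m$ near $0$ if there is a vector $u$ of formal series at $p$ with
$$\operatorname{ord}_pu=\kappa,\qquad \operatorname{ord}_p\mathcal Lu\ge2\kappa-1.$$
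Since $M$ is generic, a nonidentity formal automorphism of $(M,p)$ induces a formal CR map $\mathrm{id}+u$ with $u\ne0$. By (3), $\operatorname{ord}_pu$ is admissible. By compactness, it therefore suffices to bound the admissible integers uniformly near $0$.

If $r=0$, such a bound follows from $u=P_0\mathcal Lu$, since $\operatorname{ord}_p\delta$ is locally bounded. Assume $r\ge1$.

**Proposition 5.** *For each prime ideal $\mathfrak p\subset A$ there is $h\in A\setminus\mathfrak p$ such that the admissible integers are uniformly bounded on the set of points $p$ near $0$ that lie in the zero set of $\mathfrak p$ and satisfy $h(p)\ne0$.*

This proposition gives the required bound. Otherwise, since $A$ is Noetherian, there is an ideal maximal among those on whose zero set the admissible integers are unbounded in every neighborhood of $0$. Such an ideal $\mathfrak p$ is prime. By Proposition 5, $\mathfrak p+(h)$ has the same property, contradicting maximality.

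*Proof of Proposition 5. Step 1: a generic line through a generic point.* Write $[a]$ for the class of $a$ in $A/\mathfrak p$. Let
$$\mathbf k=\operatorname{Frac}(A/\mathfrak p)(v_1,\dots,v_m),$$
with the $v_j$ indeterminates. Expanding $a(x+tv)$ in $t$ and reducing modulo $\mathfrak p$ gives a homomorphism
$$\iota:A\to\mathbf k[[t]],\qquad \iota(a)=\sum_\alpha[\partial^\alpha a]\frac{(tv)^\alpha}{\alpha!}.$$
It is injective, because elements of $\mathfrak p$ vanish at $0$. So it extends to $R\to\mathbf k((t))$.

By Noether normalization, $A/\mathfrak p$ is finite over a subring $\mathbb C\{y_1,\dots,y_q\}$. The derivations $\partial/\partial y_i$ extend uniquely to derivations of $\mathbf k$ killing $v$. Let $\Xi$ consist of these and the $\partial/\partial v_j$. Their common constants are $\mathbb C$. Indeed, a common constant lies in $\operatorname{Frac}(A/\mathfrak p)$, and differentiating its minimal equation over $\operatorname{Frac}\mathbb C\{y\}$ shows that this equation has constant coefficients.

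Each $\xi\in\Xi$ obeys the chain rule $\xi[a]=\sum_j\xi[x_j]\,[\partial_ja]$. To see this, note that the difference of the two sides is a derivation from $A$ into a finitely generated $A$-submodule of $\mathbf k$. It kills polynomials, so it vanishes by Krull's intersection theorem.

Let $\Xi$ act coefficientwise on $\mathbf k((t))$. For $\xi\in\Xi$, and also for $\xi=t\partial_t$, we then have
$$\xi\,\iota(a)=\sum_j\xi(\iota x_j)\,\iota(\partial_ja).$$
Hence on $V=\mathbf k((t))\otimes_R\mathcal N$ the operators
$$\nabla_\xi(c\otimes z)=\xi c\otimes z+\sum_jc\,\xi(\iota x_j)\otimes\partial_jz$$
are well defined. Put $\vartheta=\nabla_{t\partial_t}$. This operator is $\mathbf k$-linear, and $\vartheta t=t(\vartheta+1)$. For $\xi\in\Xi$, the operator $\nabla_\xi$ commutes with $t$. It also commutes with $\vartheta$, because $[\xi,t\partial_t]=0$ and the $\partial_j$ commute on $\mathcal N$.

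*Step 2: an indicial polynomial with constant coefficients.* This step is a version of the constancy of exponents of an integrable connection, familiar from the theory of $b$-functions. Put
$$\Lambda=\sum_{a}\sum_{i\ge0}\mathbf k[[t]]\,\vartheta^is_a .$$
Then $\Lambda$ is $\vartheta$-stable and $V=\bigcup_jt^{-j}\Lambda$. Since $V$ is finite-dimensional, each $s_a$ satisfies a relation $\sum_ic_i(t)\vartheta^is_a=0$ with $c_i\in\mathbf k[[t]]$ not all divisible by $t$. Hence $\Lambda/t\Lambda$ is finite-dimensional over $\mathbf k$.

Let $b(X)=\sum b_iX^i$ be the minimal polynomial of $\vartheta$ on $\Lambda/t\Lambda$, with $b=1$ if this space is zero. We claim that $b\in\mathbb C[X]$.

Let $\phi$ be a monic irreducible factor of $b$, and put $T=\phi(\vartheta)$. Let $E_J\subset V/t^J\Lambda$ consist of the elements killed by a power of $T$. The space $V/t^J\Lambda$ is an increasing union of finite-dimensional $\vartheta$-stable subspaces, with successive quotients $t^j\Lambda/t^{j+1}\Lambda$ for $j<J$. On the $j$-th quotient, $\vartheta$ is conjugate to $\vartheta+j$ on $\Lambda/t\Lambda$. So only finitely many $j\in\mathbb Z$ contribute a nonzero $\phi$-primary part, and $j=0$ does contribute. It follows that for large $J$ the projections $E_{J+1}\to E_J$ are isomorphisms of nonzero finite-dimensional spaces. Identify these spaces with one space $E$.

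Fix $\xi\in\Xi$, and choose $c\ge0$ with $\nabla_\xi s_a\in t^{-c}\Lambda$ for all $a$. Then $\nabla_\xi\Lambda\subset t^{-c}\Lambda$, so $\nabla_\xi$ induces maps $V/t^{J+c}\Lambda\to V/t^J\Lambda$. Let $\phi^\xi$ be obtained by applying $\xi$ to the coefficients of $\phi$. We have
$$\nabla_\xi T^i=T^i\nabla_\xi+i\,\phi^\xi(\vartheta)T^{i-1}. \tag{10}$$
In particular, $T^iz=0$ implies $T^{i+1}\nabla_\xi z=0$. So $\nabla_\xi$ induces an additive map $E\to E$ satisfying (10).

Take the least $i\ge1$ with $T^i=0$ on $E$. By (10), $\phi^\xi(\vartheta)T^{i-1}=0$ on $E$. If $\phi^\xi\ne0$, it is coprime to $\phi$, since it has lower degree. Then $\phi^\xi(\vartheta)$ is invertible on $E$, contradicting the choice of $i$. So $\phi^\xi=0$ for every $\xi$, which proves the claim.

*Step 3: specialization.* Define meromorphic matrices
$$H(x,v,t)=t\sum_jv_jB_j(x+tv),\qquad H_0=\mathrm{Id},\qquad H_{i+1}=t\partial_tH_i+H_iH.$$
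The matrix $\delta(x+tv)^iH_i$ is holomorphic, and its Taylor coefficients in $t$ lie in $A[v]$. After expansion in $t$ and reduction modulo $\mathfrak p$, we have $\vartheta^is=H_is$.

Since $b(\vartheta)s_a\in t\Lambda$ for each $a$, there is an identity
$$\sum_i b_iH_i=t\sum_{i=0}^I\tilde G_iH_i$$
over $\mathbf k((t))$, with matrices $\tilde G_i$ over $\mathbf k[[t]]$ and $I\ge\deg b$. Truncate the $\tilde G_i$ at a high power of $t$, clear denominators, and lift the coefficients to $A$. This gives $a\in A[v]\setminus\mathfrak p[v]$ and matrices $G_i$ over $A[v,t]$ such that
$$\Psi=a\sum_ib_iH_i-t\sum_{i=0}^IG_iH_i \tag{11}$$
reduces to a matrix over $t\,\mathbf k[[t]]$.

Let $\mu$ be the order of $\iota(\delta)$, and let $\delta_\mu\in A[v]\setminus\mathfrak p[v]$ be the coefficient of $t^\mu$ in $\delta(x+tv)$. The coefficients of $t^0,\dots,t^{I\mu}$ in $\delta(x+tv)^I\Psi$ lie in $\mathfrak p[v]$. There are finitely many of them, so they all vanish on the zero set of $\mathfrak p$ in one neighborhood of $0$. For $p$ in this set,
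$$\Psi(p,v,t)=O(t)\qquad\text{whenever }\delta_\mu(p,v)\ne0. \tag{12}$$
Let $h$ be a coefficient of the polynomial $a\delta_\mu\in A[v]$ that is not in $\mathfrak p$.

*Step 4: the bound.* Let $p$ be as in (12), with $h(p)\ne0$. Let $\kappa$ be admissible at $p$, with corresponding series $u$. Choose $v\in\mathbb C^m$ such that $(a\delta_\mu)(p,v)\ne0$ and $u(p+tv)$ has order exactly $\kappa$. Put $w(t)=(Su)(p+tv)$, a vector of formal Laurent series.

Along this line, $\delta$ vanishes to order at most $\mu$. So (5) and induction on $i$ give a constant $c$, independent of $p,v,u$, such that
$$w=O(t^{\kappa-c}),\qquad u(p+tv)=Q(p+tv)\,w+O(t^{2\kappa-c}),$$
$$(t\partial_t)^iw=H_iw+O(t^{2\kappa-c}),\qquad 0\le i\le I.$$
We may take $c\ge\mu$.

Suppose $\kappa>2c$. The first two relations show that $w\ne0$ and that $\sigma=\operatorname{ord}w$ satisfies $|\sigma-\kappa|\le c$. In particular, $\sigma<2\kappa-c$. By (11) and (12),
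$$a(p,v)\,b(t\partial_t)w=t\sum_iG_i\,(t\partial_t)^iw+\Psi w+O(t^{2\kappa-c})=O(t^{\sigma+1}).$$
The coefficient of $t^\sigma$ gives $b(\sigma)=0$.

Thus either $\kappa\le2c$, or $\kappa$ lies within $c$ of a root of the fixed nonzero polynomial $b\in\mathbb C[X]$. This proves Proposition 5, and with it Theorem C. ∎

## 7. Sharpness of the hypotheses in Theorem A

**Finite type on a dense set is not enough.** Nonanalytic smooth CR diffeomorphisms at points of infinite type were found by Kossovskiy and Lamel [KL]. Here is a simple example of this kind. Near $0\in\mathbb C^2$, let
$$M=\{\operatorname{Im}w=|w|^2\arcsin|z|^2\}.$$
Where $w\ne0$, the local biholomorphism $(Z,W)=(ze^{-1/(2w)},e^{-1/w})$ sends $M$ into $\{\operatorname{Im}W=|Z|^2\}$. So the real-analytic hypersurface $M$ is Levi-nondegenerate off $\{w=0\}$, and hence holomorphically nondegenerate at $0$.

On $M$, the function $1/w-1/\operatorname{Re}w$ extends real-analytically across $\{w=0\}$. Let $\psi=e^{-1/w}$ where $\operatorname{Re}w>0$, and $\psi=0$ elsewhere. Then $\psi$ is a smooth CR function, flat at $0$. Pulling back the automorphism $(Z,W)\mapsto(Z,W)/(1+W)$ on the side $\operatorname{Re}w>0$ shows that
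$$(z,w)\mapsto\Big(\frac z{\sqrt{1+\psi}},\ \frac w{1+w\log(1+\psi)}\Big)$$
is a nontrivial germ of a smooth CR automorphism of $M$. It agrees with the identity to infinite order at $0$. In particular, Theorem C does not extend to smooth maps.

**Nondegeneracy on a dense set is not enough.** Let $\psi(w)=\exp(-(-iw)^{-1/2})$ for $\operatorname{Im}w\ge0$, extended smoothly to $\mathbb C$. It is flat at $0$. Near $0\in\mathbb C^3$, let
$$M=\Big\{\operatorname{Im}w=|z_1|^2+\big(\operatorname{Re}(z_2\overline{\psi(w)})\big)^2\Big\}.$$
This hypersurface is of finite type at $0$. The part where $w\ne0$ is connected and real-analytic, and it is strictly pseudoconvex where $z_2=0$. So $M$ is Levi-nondegenerate on a dense open set. Nevertheless,
$$(z_1,z_2,w)\mapsto(z_1,\ z_2+i\psi(w),\ w)$$
is a nontrivial smooth CR automorphism that agrees with the identity to infinite order at $0$.
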